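\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\wass}{\mathscr{W}_2}
\newcommand{\dw}{\mathrm{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Es}{E_{\mathrm{step}}}
\newcommand{\Ej}{E_{\mathrm{jump}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[Wasserstein spaces at large scale]{Large-scale geometry of Wasserstein spaces: invariance of dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Wasserstein space $\wass(X)$ of a metric space $X$ consists of its probability measures with finite second moment, metrized by optimal transport. By the work of Bertrand and Kloeckner and its recent extensions, a geodesic space $X$ can be recovered from the isometry class of $\wass(X)$. Here we allow distances to be distorted by arbitrary multiplicative and additive constants. We prove that the dimension of a Euclidean space can still be recovered: $\wass(\R^N)$ embeds quasi-isometrically into $\wass(\R^d)$ only if $N\le d$.
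\end{abstract}

\maketitle

\section{Introduction}

How much of a space $X$ is visible in its Wasserstein space $\wass(X)$? For isometries the answer is now known. Kloeckner \cite{K10} treated Euclidean spaces, Bertrand and Kloeckner \cite{BK} treated negative curvature, and Lenze \cite{Lenze}, building on \cite{ACL}, has classified the isometries of $\wass(X)$ for every geodesic Polish space $X$. These proofs rest on exact relations between distances, and give nothing once distances may be distorted. Our aim is to obtain rigidity for bi-Lipschitz maps and quasi-isometries.

\subsection{Main results}

Our main result settles the question for Euclidean spaces.

\begin{theo}\label{theo:main}
Let $N,d\ge1$. There is a quasi-isometric embedding of $\wass(\R^N)$ into $\wass(\R^d)$ if and only if $N\le d$. In particular, these spaces are quasi-isometric, or bi-Lipschitz equivalent, only when $N=d$.
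\end{theo}

Over compact manifolds, Kloeckner \cite{K12} detected the dimension by covering numbers. This fails over $\R^d$: a small mass can travel very far at a small cost, so balls of $\wass(\R^d)$ are not totally bounded. In fact $\wass(\R)$ contains Euclidean balls of every radius and dimension \cite{K10}, and $\wass(\R^3)$ contains the square root of every finite metric almost isometrically \cite{ANN}. The case $d=1$ of Theorem \ref{theo:main} follows from work of Austin and Naor reported in \cite{ANN}. For $d\ge2$ we know of no earlier result, even for bi-Lipschitz equivalence.

The proof gives more. It applies to measures on a cube, and it allows any number of copies of $\wass(\R^d)$ in the target.

\begin{theo}\label{theo:sum}
Let $N>d\ge1$ and let $\Omega$ be a measure space. Then $L^2(\Omega;\wass(\R^d))$ contains neither a bi-Lipschitz copy of $\wass([0,1]^N)$ nor a quasi-isometric copy of $\wass(\R^N)$.
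\end{theo}

Sliced Wasserstein distances, which average over linear projections, are known not to be equivalent to the Wasserstein distance \cite{BG,KT}. By Theorem \ref{theo:sum}, no quadratic average of transport distances in dimension $N-1$ is equivalent to it, whatever nonlinear operations are first applied to the measures.

We also deduce a large-scale form of the recovery theorem of \cite{BK} when one of the two spaces is Euclidean.

\begin{coro}\label{coro:hadamard}
Let $X$ be a Hadamard space on which a discrete group acts properly and cocompactly by isometries. Then $\wass(X)$ is quasi-isometric to $\wass(\R^d)$ if and only if $X$ is quasi-isometric to $\R^d$.
\end{coro}

\begin{rema}
We only treat the quadratic cost. The linear analogue of Theorem \ref{theo:main} for the exponent $1$ is the isomorphism problem for Lipschitz-free spaces over $\R^N$ (see \cite{Mason}), which we do not address. Nor do we decide whether $\wass(X)$ determines a general $X$ up to quasi-isometry.
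\end{rema}

\subsection{Preliminaries and notation}

We refer to \cite{Villani} for optimal transport and to \cite{HLW} for expanders. The letters $C,c$ denote positive constants that may change from line to line. They depend only on the dimensions and on the parameters $\alpha,\gamma$ introduced below.

\subsubsection{Wasserstein spaces}

The distance on $\wass(X)$ is given by $\dw^2(\mu,\nu)=\min\E\,d(Y,Y')^2$, where $Y$ has law $\mu$ and $Y'$ has law $\nu$. Its square is convex in each argument. We write $\langle f,\mu\rangle=\int f\,d\mu$. The space $L^2(\Omega;\wass(\R^d))$ consists of the measurable families $(\mu^\omega)$ at finite distance from the constant family $\delta_0$, for the distance $(\int\dw^2(\mu^\omega,\nu^\omega)\,d\omega)^{1/2}$.

A map $\Phi$ between metric spaces is an \emph{$(L,\tau)$-embedding} if
\[L^{-1}d(x,y)-\tau\le d(\Phi x,\Phi y)\le L\,d(x,y)+\tau\qquad\text{for all }x,y.\]
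It is a quasi-isometric embedding if this holds for some $L,\tau$, and a bi-Lipschitz embedding if one can take $\tau=0$. A Hadamard space is, as in \cite{BK}, a complete, locally compact $\mathrm{CAT}(0)$ space.

\subsubsection{Expanders}\label{sec:expanders}

Let $G$ be a $\Delta$-regular graph with vertex set $V$, $|V|=n\ge3$, and path metric $d_G$. Let $P$ be the operator of the lazy random walk. We say that $G$ has \emph{gap $\gamma>0$} if $\|Pu\|_2\le(1-\gamma)\|u\|_2$ for all $u$ of mean zero. Norms and expectations refer to uniform probability measures. The letters $p,q$ stand for independent vertices, and $e=(p,p')$ for an oriented edge. We use three standard facts.

First, every $u:V\to\R$ satisfies
\begin{equation}\label{eq:poincare}
\operatorname{Var}u\le C\,\E|u(p)-u(p')|^2.
\end{equation}
Second, there is $T\le C\log n$ such that
\begin{equation}\label{eq:mixing}
P^T(p,q)\ge\frac1{2n}\quad\text{for all }p,q;
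\end{equation}
in particular $\diam G\le C\log n$.

Third, let $z$ be an antisymmetric function on oriented edges, with values in a Hilbert space. Put $\partial z(p)=\frac1{2\Delta}\sum_{p'\sim p}z(p,p')$ and $Kz=\sum_{t\ge0}P^t\partial z$. Then $\partial z$ and $Kz$ have mean zero, and
\begin{equation}\label{eq:K}
\|Kz\|_2\le C\|z\|_2,\qquad \|Kz\|_\infty\le C\log n\,\|z\|_\infty .
\end{equation}
The second bound comes from $\|P^tu\|_\infty\le\min(1,\sqrt n(1-\gamma)^t)\|u\|_\infty$ for $u$ of mean zero. If $z(p,p')=h(p)-h(p')$, then $\partial z=h-Ph$ and $Kz=h-\E h$.

\subsection{Strategy of proof}

Consider $k$ indistinguishable particles on an expander with $n$ vertices, where $k$ is a power of $n$ slightly below $n$. Passing from one random configuration to another takes about $k\log n$ steps. In Section \ref{sec:reduction} we represent configurations by measures on $[0,1]^N$, so that squared distances count steps. Typical distances are then about $\eps$, where $n\approx\eps^{-(N-1)/2}$.

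In Section \ref{sec:inequality} we show that this is impossible in a bounded subset of $\wass(\R^d)$ when $k$ is much larger than $\eps^{-(d-1)/2}$. The distance between two measures is certified by a potential with Lipschitz gradient. At precision $\eps$, we cut this potential into local pieces, each described by roughly $\eps^{-(d-1)/2}$ bits. Such a piece cannot follow $k$ particles at once. This yields a Poincar\'e inequality in which $k\log n$ is replaced by $k\sqrt{\log n}$.

Our construction needs $N\ge3$. The remaining case $N=2$, $d=1$ is treated in the appendix.

\section{Reduction to a Poincar\'e inequality}\label{sec:reduction}

In this section we state the inequality and derive from it the results of the introduction.

\subsection{Particles on an expander}

A family $(\mu_a)_{a\in V^k}$ in $\wass(\R^d)$ is \emph{symmetric} if $\mu_a$ is unchanged when the coordinates of $a$ are permuted. For $b\in V^{k-1}$ and $p\in V$, we write $\mu_{b,p}$ for the measure indexed by $b$ completed with $p$. With $a,a'\in V^k$ and $b\in V^{k-1}$ uniform and independent, set
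\begin{align*}
A&=\E\,\dw^2(\mu_a,\mu_{a'}), & \Es&=\E\,\dw^2(\mu_{b,p},\mu_{b,p'}),\\
\sigma^2&=\E\,\dw^2(\mu_a,\delta_0), & \Ej&=\E\,\dw^2(\mu_{b,p},\mu_{b,q}).
\end{align*}
Thus one particle crosses an edge in $\Es$, and moves to a random vertex in $\Ej$.

\begin{theo}\label{theo:ineq}
Let $d\ge1$ and $\alpha>(d-1)/2$. Let $G$ be a regular graph with $n\ge3$ vertices and gap $\gamma$. If $0<\eps\le1/2$ and $k\ge\eps^{-\alpha}\log^6n$, then every symmetric family $(\mu_a)_{a\in V^k}$ in $\wass(\R^d)$ satisfies
\begin{equation}\label{eq:main}
A\le C\left(k\sqrt{\Es\Ej}+\eps^2\sigma^2\right).
\end{equation}
\end{theo}

By integration and the Cauchy--Schwarz inequality, \eqref{eq:main} holds with the same constant in $L^2(\Omega;\wass(\R^d))$.

\subsection{Wiring an expander}

The next lemma is a variant of the thick embeddings of Kolmogorov and Barzdin \cite{KB}, extended to higher dimensions by Gromov and Guth \cite{GG}. Taking a product graph makes the construction explicit.

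\begin{lemm}\label{lemm:wiring}
Let $N\ge3$. For infinitely many $M$ there is a $3(N-1)$-regular graph $G$, with $n=M^{N-1}$ vertices and gap $c$, having the following property. For every $\delta\in(0,1)$ there are sets $T_p\subset[0,CM]^N$, $p\in V$, each a connected union of at most $C$ segments, such that $\dist(T_p,T_q)=\delta$ if $p,q$ are adjacent, and $\dist(T_p,T_q)\ge1$ if they are distinct and not adjacent.
\end{lemm}

\begin{proof}
Let $H$ be a member of a family of $3$-regular expanders, with vertex set $\{1,\dots,M\}$. Let $G$ be its Cartesian power with $N-1$ factors. Its gap is that of $H$ divided by $N-1$.

Orient the edges of $H$. Number the pairs $(l,e)$, where $1\le l\le N-1$ and $e$ is an edge of $H$, from $1$ to $h=3(N-1)M/2$. For each $l$ fix $l'\ne l$ in $\{1,\dots,N-1\}$, and let $u_l$ be the $l'$-th basis vector of $\R^{N-1}$.

To each $p\in V=\{1,\dots,M\}^{N-1}$ attach the pillar $\{2p\}\times[0,h]$. Suppose that $q$ is obtained from $p$ by moving the $l$-th coordinate along the oriented edge $e$. At the height numbered by $(l,e)$, draw the horizontal polygonal arm with successive vertices
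\[2p,\quad 2p+u_l,\quad 2q+u_l,\quad 2q+\delta u_l .\]
Let $T_p$ be the union of the pillar of $p$ and of the arms starting from it.

Arms at different heights are at distance at least $1$. So are two arms at the same height: they differ by a nonzero even translation orthogonal to direction $l$, and have width at most $1$ in the directions other than $l$. Finally, the arm above is at distance $\delta$ from the pillar of $q$, and at distance at least $1$ from all pillars other than those of $p$ and $q$.
\end{proof}

\subsection{Measures supported on the wiring}

Mass can be passed along a chain of closely spaced atoms at a very small quadratic cost. This device is due to Andoni, Naor and Neiman \cite{ANN}; here we must keep track of the number of atoms.

\begin{lemm}\label{lemm:beads}
Let $G$ be as in Lemma \ref{lemm:wiring} and let $k\le n$. There are a symmetric family $(\omega_a)_{a\in V^k}$ in $\wass([0,1]^N)$ and a number $\beta\ge c/(nM^4\log^2n)$ such that
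\begin{align}
\dw^2(\omega_{b,p},\omega_{b,q})&\le C\beta\,d_G(p,q),\label{eq:upper}\\
\dw^2(\omega_a,\omega_{a'})&\ge\beta\sum_{i=1}^kd_G\big(a_i,\{a'_1,\dots,a'_k\}\big).\label{eq:lower}
\end{align}
\end{lemm}

\begin{proof}
Take $\delta^2=1/(2\diam G)$ and $\ell=\delta^2/M$. Choose $Z_p\subset T_p$, with $|Z_p|\le CM/\ell$, so that any two of its points are joined by a chain in $Z_p$ with steps at most $\ell$. Include in $Z_p$ points realizing the distances $\delta$ to the adjacent sets. Fix $z_p\in Z_p$. With $Z=\bigcup Z_p$ and $m_0=|Z|+k\le CnM^2/\delta^2$, put
\[\omega_a=\frac1{m_0}\Big(\sum_{z\in Z}\delta_z+\sum_{i=1}^k\delta_{z_{a_i}}\Big),\qquad\beta=\frac{\delta^2}{m_0}.\]

Following a shortest path of $G$, join $z_p$ to $z_q$ by a chain of distinct points of $Z$. Each crossing between two sets $Z_{p'}$ has squared length $\delta^2$. The squared steps within one set add up to at most $(CM/\ell)\ell^2=C\delta^2$. Moving a mass $1/m_0$ from each point of the chain to the next gives \eqref{eq:upper}.

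For $z\in Z_p$ let $\varphi(z)=\delta^2d_G(p,\{a_1',\dots,a_k'\})$. Points $z\in Z_p$ and $z'\in Z_q$ satisfy $|z-z'|^2\ge\delta^2d_G(p,q)\ge\varphi(z)-\varphi(z')$. Hence $\dw^2(\omega_a,\omega_{a'})\ge\langle\varphi,\omega_a-\omega_{a'}\rangle$, which is \eqref{eq:lower}.

It remains to rescale by $1/(CM)$ to fit in the unit cube. This divides $\beta$ by $(CM)^2$, and $\delta^{-2}\le C\log n$ gives the announced bound.
\end{proof}

\subsection{Non-embeddability}

Both assertions of Theorem \ref{theo:sum} come from the following statement.

\begin{prop}\label{prop:noemb}
Let $N>d\ge1$ and $L,R\ge1$. There is $\tau>0$ such that no $(L,\tau)$-embedding of $\wass([0,1]^N)$ into a space $L^2(\Omega;\wass(\R^d))$ takes its values in the ball of radius $R$ about $\delta_0$.
\end{prop}

\begin{proof}
For $N=2$ see the appendix. Assume $N\ge3$. Choose $\alpha$ with $d-1<2\alpha<N-1$, and then $\eta>0$ so small that
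\[\alpha\Big(\eta+\frac2{N-1}\Big)<1-\eta .\]
Apply Lemma \ref{lemm:beads} with $M$ large and $k=\lceil n^{1-\eta}\rceil$. Put $\eps=n^{-\eta}M^{-2}$ and $\tau=\sqrt\beta$. For $M$ large we have
\[k\ge\eps^{-\alpha}\log^6n,\qquad \eps^2\le k\beta .\]

Suppose that $\Phi$ is an embedding as in the statement, and let $\mu_a=\Phi(\omega_a)$. Then $\sigma\le R$, and \eqref{eq:upper} gives $\Es\le CL^2\beta$ and $\Ej\le CL^2\beta\log n$. At most $k\Delta^{\rho+1}$ vertices lie within distance $\rho$ of a given set of $k$ vertices. So each term of the sum in \eqref{eq:lower} has expectation at least $c\eta\log n$, and
\[A\ge c\eta L^{-2}k\beta\log n-\beta .\]
Inserting these bounds in \eqref{eq:main} and dividing by $k\beta$, we get
\[c\eta L^{-2}\log n\le 1+C\big(L^2\sqrt{\log n}+R^2\big).\]
This is false when $M$ is large enough in terms of $N,d,L,R$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{theo:main} and \ref{theo:sum}]
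A bi-Lipschitz embedding of $\wass([0,1]^N)$ has bounded image, so it is excluded by Proposition \ref{prop:noemb}.

Let $\Phi$ be an $(L,\tau_0)$-embedding of $\wass(\R^N)$. Dilations act on the source and on the target, and $\Phi_t(\mu)=t^{-1}\Phi(t\mu)$ is an $(L,\tau_0/t)$-embedding. For $t$ large it maps $\wass([0,1]^N)$ into the ball of radius $L\sqrt N+1$ about $\delta_0$, which again contradicts the proposition.

This proves Theorem \ref{theo:sum}. Theorem \ref{theo:main} follows, since an isometric embedding $\R^N\to\R^d$ induces one between the Wasserstein spaces.
\end{proof}

\begin{rema}
For $d\ge3$, the same computation with $N=d$ and $\Phi$ the inclusion shows that Theorem \ref{theo:ineq} fails for every $\alpha<(d-1)/2$. The threshold is therefore sharp, and the term $\eps^2\sigma^2$ cannot be removed.
\end{rema}

\subsection{The case of Hadamard spaces}

\begin{proof}[Proof of Corollary \ref{coro:hadamard}]
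A quasi-isometry between Polish spaces and its quasi-inverse can be made Borel by factoring through countable nets. Their push-forwards are then quasi-inverse quasi-isometries of the Wasserstein spaces. This gives one implication.

Conversely, assume that $\wass(X)$ is quasi-isometric to $\wass(\R^d)$. Let $\Gamma$ be the group; it is finitely generated and quasi-isometric to $X$. If $\Gamma$ is not amenable, its Cayley graph contains a bi-Lipschitz copy of the infinite binary tree \cite{BS}. Using Dirac masses, we obtain a quasi-isometric embedding $v\mapsto\mu_v$ of this tree into $\wass(\R^d)$.

Glue optimal plans along the edges of the tree. This gives random vectors $Y_v$ of law $\mu_v$ with $\|Y_v-Y_w\|_2\ge\dw(\mu_v,\mu_w)$, and equality for adjacent vertices. So $v\mapsto Y_v$ is a quasi-isometric embedding into a Hilbert space. Adding an orthonormal family $(e_v)$ in an orthogonal summand makes it bi-Lipschitz, which is impossible by Bourgain's theorem \cite{Bourgain}.

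Thus $\Gamma$ is amenable. An amenable group acting properly and cocompactly on a Hadamard space is virtually abelian \cite{AB}, so $X$ is quasi-isometric to some $\R^N$. Here $N\ge1$ because $\wass(X)$ is unbounded, and Theorem \ref{theo:main} gives $N=d$.
\end{proof}

\section{Proof of the Poincar\'e inequality}\label{sec:inequality}

It remains to prove Theorem \ref{theo:ineq}. We call a function on $\R^d$ \emph{$\Lambda$-smooth} if it is $C^1$ with $\Lambda$-Lipschitz gradient.

\subsection{Smooth potentials}

The first inequality in the next lemma is the extension of Rio's inequality due to Bo{\l}botowski and Bouchitt\'e \cite{BB}. We also need the gradient bounds, so we give a proof.

\begin{lemm}\label{lemm:potential}
Let $\mu,\nu\in\wass(\R^d)$ with $\dw(\nu,\delta_0)=1$. There is a $1$-smooth function $f$ with $f(0)=0$ and $|\nabla f(0)|\le5$ such that
\[\langle f,\mu-\nu\rangle\ge\tfrac14\dw^2(\mu,\nu),\qquad\int|\nabla f|^2d\nu\le\dw^2(\mu,\nu).\]
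\end{lemm}

\begin{proof}
Let $s=\dw(\mu,\delta_0)$, so that $s-1\le\dw(\mu,\nu)\le s+1$. If $s\ge3$, then $f(x)=|x|^2/2$ works, because $(s^2-1)/2\ge(s+1)^2/4$.

Assume $s<3$. An optimal plan is concentrated on pairs $(x,y)$ with $y\in\partial u(x)$, for some proper lower semicontinuous convex function $u$. The Moreau envelope $u_1(\xi)=\min_x(u(x)+|x-\xi|^2/2)$ is convex and $1$-smooth. It satisfies $\nabla u_1(x+y)=y$ whenever $y\in\partial u(x)$. Hence
\[f(z)=\tfrac12|z|^2-\tfrac12u_1(2z)+\tfrac12u_1(0)\]
is $1$-smooth, and $\nabla f(z)=w$ for $z=(x+y)/2$ and $w=(x-y)/2$. Expanding at $z$ gives
\[f(x)-f(y)\ge2|w|^2-|w|^2=\tfrac14|x-y|^2,\qquad|\nabla f(y)|\le2|w|=|x-y| .\]
Integration yields the two inequalities. Finally $|\nabla f(0)|\le\|\nabla f\|_{L^2(\nu)}+1\le5$.
\end{proof}

\subsection{Cutting a potential}

We want to localize $f$ without increasing $\int|\nabla f|^2d\nu$ too much. An ordinary cutoff creates large gradients where $f$ is large, so we first truncate the values of $f$.

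Let $N_t(U)$ denote the closed $t$-neighborhood of a set $U$. By mollification, there is a smooth $\chi:\R^d\to[0,1]$ equal to $1$ near $\overline U$ and supported in $N_t(U)$, with $|\nabla\chi|\le C/t$ and $|\nabla^2\chi|\le C/t^2$. We call it a cutoff of $U$ at scale $t$.

\begin{lemm}\label{lemm:cut}
Let $h$ be $\Lambda$-smooth, let $U$ be a closed ball or half-space, and let $0<s\le t$. Assume that $|h|\le\Lambda s^2$ and $|\nabla h|\le\Lambda s$ on $\partial U$. Then there is a $C\Lambda$-smooth function $h^U$, equal to $h$ on $U$ and supported in $\supp h\cap N_t(U)$, such that
\[|\nabla h^U|\le C|\nabla h|+C\Lambda s^2/t\qquad\text{outside }U.\]
\end{lemm}

\begin{proof}
We may assume $\Lambda=1$. Let $\psi$ be a cutoff of $\{|\nabla h|\le2s\}$ at scale $s$. Let $\theta:\R\to\R$ be smooth and equal to the identity on $[-3s^2,3s^2]$, with $|\theta|\le Cs^2$, $|\theta'|\le1$ and $|\theta''|\le C/s^2$. Put $g=\psi\cdot(\theta\circ h)$, which is supported in $\supp h$.

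On the support of $\psi$ we have $|\nabla h|\le3s$, and wherever $\nabla\psi\ne0$ we have $|\nabla h|>2s$. Therefore
\[|g|\le Cs^2,\qquad|\nabla g|\le C\min(s,|\nabla h|).\]
Almost everywhere, $\nabla^2g$ is a sum of terms of size $|\theta||\nabla^2\psi|$, $|\nabla\psi||\nabla h|$, $\psi|\theta''||\nabla h|^2$ and $|\nabla^2h|$. All are bounded by $C$, so $g$ is $C$-smooth.

On $N_s(\partial U)$ we have $|\nabla h|\le2s$ and $|h|\le3s^2$, so $g=h$ there. Let $\chi$ be a cutoff of $U$ at scale $t$. Define $h^U=h$ on $U$ and $h^U=\chi g$ outside. The two formulas agree near $\partial U$. Moreover $|\nabla(\chi g)|\le|\nabla g|+Cs^2/t$, and almost everywhere $|\nabla^2(\chi g)|\le C(1+s/t+s^2/t^2)\le C$.
\end{proof}

From now on $\eps\in(0,1/2]$ is fixed and $r(x)=\max(1,|x|)$.

\begin{defi}
A \emph{slicing} of a closed set $Q$ is a sequence $(U_i)_{i\ge0}$ of closed balls or half-spaces whose interiors cover $\R^d$, together with numbers $0<s_i\le t_i$, such that
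\[N_{t_i}(U_i)\subset U_{i+1},\qquad s_i^2/t_i\le2\eps r\ \text{ on }Q\setminus U_i .\]
Its \emph{slices} are the sets $Q_i=(Q\cap U_{i+1})\setminus\operatorname{int}U_{i-1}$, where $U_{-1}=\emptyset$.
\end{defi}

A point lies in at most three slices. Suppose that $h$ is $C$-smooth, supported in $Q$, and satisfies
\begin{equation}\label{eq:small}
|h|\le Cs_i^2\quad\text{and}\quad|\nabla h|\le Cs_i\quad\text{on }\partial U_i,\text{ for all }i.
\end{equation}
Apply Lemma \ref{lemm:cut} and put $h_i=h^{U_i}-h^{U_{i-1}}$, with $h^\emptyset=0$. We obtain $C$-smooth functions such that
\begin{equation}\label{eq:slice}
h=\sum_ih_i,\qquad\supp h_i\subset Q_i,\qquad|\nabla h_i|\le C(|\nabla h|+\eps r).
\end{equation}

\subsection{Local pieces of small entropy}

The following proposition is the source of the exponent $(d-1)/2$. Condition \eqref{eq:small} only involves hypersurfaces, and only at resolution about $\sqrt\eps$. It can therefore be enforced by subtracting from $h$ a function taken from a short list.

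\begin{prop}\label{prop:pieces}
Let $\alpha>(d-1)/2$, and let $\nu\in\wass(\R^d)$ satisfy $\dw(\nu,\delta_0)=1$. Let $\mathcal F$ be a finite set of $1$-smooth functions $f$ with $f(0)=0$ and $|\nabla f(0)|\le5$. Then there are:
\begin{itemize}
\item a locally finite family of compact sets $Q$, covering each point at most $C$ times;
\item for each $Q$, a set $\cG_Q$ of $C$-smooth functions supported in $Q$, with $\log|\cG_Q|\le C\eps^{-\alpha}$;
\item for each $Q$ and each $f\in\mathcal F$, an element $g_{Q,f}\in\cG_Q$;
\end{itemize}
such that
\[\Big|f-\sum_Qg_{Q,f}\Big|\le C\eps^2r^2,\qquad\sum_Q\int|\nabla g_{Q,f}|^2d\nu\le C\Big(\int|\nabla f|^2d\nu+\eps^2\Big).\]
The constants do not depend on $\eps$, $\nu$ or $\mathcal F$.
\end{prop}

\begin{proof}
Fix an integer $J$ with $(d-1)/2+d/J<\alpha$. We slice $\R^d$, then each nonempty slice, and so on, $dJ+2$ times in all. Since this number is fixed, constants may grow by a bounded factor at each generation.

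\emph{The sets.} Slice $\R^d$ with $U_i=\overline B(0,\eps^{-i})$, $s_i=\eps^{-i}$ and $t_i=\eps^{-i-1}/2$. The slices form the first generation. On each of them, $\max r\le\eps^{-2}\min r$.

Slice each set of the first generation with $U_i=\overline B(0,2^i)$, $s_i=\sqrt\eps\,2^i$ and $t_i=2^i$. On a resulting slice we have $R/2\le r\le2R$, where $R=2^i$. Its descendants inherit this value of $R$.

Then perform $J$ rounds, each made of $d$ successive slicings, one for each coordinate $x_l$. In round $j$, a set $Q$ is sliced with
\[t_i=t=R\eps^{j/J},\qquad s_i=s=\sqrt{\eps Rt},\qquad U_i=\{x_l\le\min_Qx_l+it\}.\]
These are slicings, because $\eps R\le t$ and $s^2/t=\eps R$. During round $j$ the sets lie in cubes of side $4R\eps^{(j-1)/J}$. The sets of the last generation have diameter at most $C\eps R$.

Our family consists of the sets of all generations but the last. For such a set $Q$, with its slicing $(U_i)$, choose a maximal $s_i$-separated subset of each $Q\cap\partial U_i$, and call its points \emph{marks}.

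In the first generation there are at most $C\log(1/\eps)\,\eps^{-(d-1)/2}$ marks in $Q$. In round $j$, at most $C\eps^{-1/J}$ hyperplanes meet $Q$. Each carries at most $C(\eps^{-1/J}t/s)^{d-1}$ marks, and $t/s\le\eps^{-1/2}$. So $Q$ always has at most
\begin{equation}\label{eq:marks}
C\log(1/\eps)\,\eps^{-(d-1)/2-d/J}
\end{equation}
marks. Note also that $\diam Q\le C\eps^{-3}s_i$ whenever $\partial U_i$ meets $Q$.

\emph{The functions.} We define inductively, for each $f\in\mathcal F$ and each set $Q$, a $C$-smooth function $f_Q$ supported in $Q$. The function $f$ satisfies \eqref{eq:small} for the initial slicing of $\R^d$. So \eqref{eq:slice} writes it as a sum of functions $f_Q$ over the first generation.

Assume that the $f_Q$ are defined for some $Q$ that is not in the last generation. Say that two of them are equivalent if, at every mark on every $\partial U_i$, the integer parts of $f_Q/s_i^2$ and of the coordinates of $\nabla f_Q/s_i$ are the same for both. Since $|f_Q|\le C(\diam Q)^2$ and $|\nabla f_Q|\le C\diam Q$, these integers are bounded by $C\eps^{-6}$. By \eqref{eq:marks} and the choice of $J$, there are at most $\exp(C\eps^{-\alpha})$ classes.

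In each class pick a member minimizing the energy $\mathcal E(g)=\int|\nabla g|^2d\nu$. These members form $\cG_Q$, and $g_{Q,f}$ is the one equivalent to $f_Q$. The difference $h=f_Q-g_{Q,f}$ satisfies the bounds of \eqref{eq:small} at the marks. It satisfies them on all of $Q\cap\partial U_i$ by smoothness, and it vanishes outside $Q$. Thus \eqref{eq:slice} gives
\[f_Q=g_{Q,f}+\sum_{Q'}f_{Q'},\]
where $Q'$ runs over the slices of $Q$. This defines the next generation of functions.

\emph{The estimates.} By minimality, $\mathcal E(g_{Q,f})\le\mathcal E(f_Q)$. Hence by \eqref{eq:slice},
\[\sum_{Q'}\mathcal E(f_{Q'})\le C\mathcal E(f_Q)+C\eps^2\int_Qr^2d\nu ,\]
and the same holds for the initial slicing of $f$. Each generation has bounded overlap and $\int r^2d\nu\le2$, so the energy bound follows by induction.

Finally, $f-\sum g_{Q,f}$ is the sum of the $f_Q$ over the last generation. There $|f_Q|\le C(\diam Q)^2\le C\eps^2r^2$, and the overlap is bounded.
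\end{proof}

\subsection{Sampling on an expander}

We now show that a small class of functions on $G$ cannot correlate much with a random sample. The increments of these functions have a Hilbertian part, on which the gap acts directly, and a remainder, for which the size of the class matters. The use of a large ball in a weighted expander is borrowed from Leighton and Rao \cite{LR}.

\begin{lemm}\label{lemm:sampling}
Let $G$ be as in Section \ref{sec:expanders}, let $H$ be a Hilbert space, and let $\cG$ be a nonempty set with at most $e^m$ elements. Suppose we are given $h_g:V\to\R$ and $\phi_g\in H$ for each $g\in\cG$, and $v_e\in H$ and $w_e\ge0$ for each oriented edge $e=(p,p')$, such that
\[|h_g(p)-h_g(p')-\langle\phi_g,v_e\rangle|\le w_e\qquad\text{for all }g,e.\]
Let $p_1,\dots,p_j$ be independent uniform vertices, let $\lambda>0$, and put $\kappa=\E(w_e+\|v_e\|^2/\lambda)$. Then
\[\E\max_{g\in\cG}\Big(\sum_{i=1}^j\big(h_g(p_i)-\E h_g\big)-\lambda\|\phi_g\|^2\Big)\le C\big(j+\sqrt{jm}\log^3n\big)\kappa .\]
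\end{lemm}

\begin{proof}
Give each edge the length $(w_e+\|v_e\|^2/\lambda)^{1/2}$, for the orientation that makes it smaller. Let $\rho$ be the resulting path pseudometric; note that $\E\rho(p,p')^2\le\kappa$. Summing the hypothesis along shortest paths, we find vectors $v_{pq}=-v_{qp}$, independent of $g$, such that
\begin{equation}\label{eq:paths}
\|v_{pq}\|^2\le\lambda\rho(p,q)^2,\qquad|h_g(p)-h_g(q)-\langle\phi_g,v_{pq}\rangle|\le\rho(p,q)^2 .
\end{equation}

By \eqref{eq:mixing} and the triangle inequality along a random walk of length $T$, we have $\E\rho(p,q)\le2T\sqrt\kappa$. Hence some closed $\rho$-ball $B$ of radius $4T\sqrt\kappa$ contains at least half of the vertices. Let $\pi(p)$ be a point of $B$ nearest to $p$, and let $u(p)=\rho(p,B)$. As $u$ is $1$-Lipschitz for $\rho$ and vanishes on $B$, \eqref{eq:poincare} gives
\[\E u^2\le2\operatorname{Var}u\le C\kappa .\]

Apply \eqref{eq:paths} to the pairs $(p,\pi(p))$ and $(\pi(p),\pi(p'))$. This gives
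\begin{align*}
h_g(p)&=h_g(\pi(p))+\langle\phi_g,v_{p\,\pi(p)}\rangle+y_g(p),\\
h_g(\pi(p))-h_g(\pi(p'))&=\langle\phi_g,v'(p,p')\rangle+z_g(p,p'),
\end{align*}
where $v'(p,p')=v_{\pi(p)\pi(p')}$ and $z_g$ are antisymmetric. We have $|y_g|\le u^2$ and $|z_g|\le C\kappa\log^2n$. Moreover $\E\|v'\|^2\le C\lambda\kappa$, because $\rho(\pi(p),\pi(p'))\le u(p)+\rho(p,p')+u(p')$.

Applying the operator $K$ to the second line, we obtain
\[h_g-\E h_g=\langle\phi_g,S\rangle+(y_g-\E y_g)+Kz_g,\]
where $S(p)=v_{p\,\pi(p)}-\E v_{q\,\pi(q)}+Kv'(p)$. We sum over the sample and bound the three terms separately.

By \eqref{eq:K}, $S$ has mean zero and $\E\|S\|^2\le C\lambda\kappa$. So
\[\E\max_g\Big(\big\langle\phi_g,\textstyle\sum_iS(p_i)\big\rangle-\lambda\|\phi_g\|^2\Big)\le\dfrac1{4\lambda}\E\big\|\textstyle\sum_iS(p_i)\big\|^2\le Cj\kappa .\]
The second term is bounded, uniformly in $g$, by $\sum_i(u(p_i)^2+\E u^2)$, which has expectation at most $Cj\kappa$. Last, $Kz_g$ has mean zero and is bounded by $C\kappa\log^3n$, by \eqref{eq:K}. Hoeffding's maximal inequality gives
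\[\E\max_g\sum_iKz_g(p_i)\le C\sqrt{jm}\,\kappa\log^3n .\qedhere\]
\end{proof}

\subsection{Replacing the particles one at a time}

We now assemble the pieces. Identity \eqref{eq:hybrid} below is in the spirit of the formula of Ivanisvili, van Handel and Volberg \cite{IVV} on the discrete cube. It is where the symmetry of the family is used.

\begin{proof}[Proof of Theorem \ref{theo:ineq}]
By continuity and scaling, we may assume that the $\mu_a$ have compact support and that $\sigma=1$. Set
\[\nu=\E\mu_a,\qquad A_0=\E\,\dw^2(\mu_a,\nu),\qquad D=\sqrt{\Es\Ej}.\]
Then $\dw(\nu,\delta_0)=1$. The triangle inequality gives $A\le4A_0$, and also $\Es\le4\Ej$, so that $\Es\le2D$.

Let $f_a$ be given by Lemma \ref{lemm:potential} for the pair $(\mu_a,\nu)$, chosen to depend only on $\mu_a$. Apply Proposition \ref{prop:pieces} to these functions. Write $g_{Q,a}=g_{Q,f_a}$ and $F_a=\sum_Qg_{Q,a}$, keeping only the finitely many $Q$ that meet $\supp\nu$. Then $F_a$ is symmetric in $a$, and
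\begin{equation}\label{eq:start}
\tfrac14A_0\le\E\langle F_a,\mu_a-\nu\rangle+C\eps^2 .
\end{equation}

\emph{Step 1: an identity.} Let $a=(p_1,\dots,p_k)$, and let $q_1,\dots,q_k$ be further independent uniform vertices. Put
\[I_j=\E\langle F_a,\mu_{(q_1,\dots,q_j,p_{j+1},\dots,p_k)}\rangle ,\]
so that $\E\langle F_a,\mu_a-\nu\rangle=I_0-I_k$. Fix $j\ge1$. The tuple $b=(q_1,\dots,q_{j-1},p_{j+1},\dots,p_k)$ is uniform in $V^{k-1}$ and independent of $p_1,\dots,p_j$. Let $\nu_b$ be the average of $\mu_{b,q}$ over $q\in V$. Then $I_{j-1}-I_j=\E\langle F_a,\mu_{b,p_j}-\nu_b\rangle$. Permuting $p_1,\dots,p_j$ changes neither $F_a$ nor $b$, so
\begin{equation}\label{eq:hybrid}
I_{j-1}-I_j=\frac1j\,\E\sum_Q\sum_{i=1}^j\langle g_{Q,a},\mu_{b,p_i}-\nu_b\rangle .
\end{equation}

\emph{Step 2: increments along an edge.} Fix $b$ and an oriented edge $e=(p,p')$. By the gluing lemma there are random vectors $X,X',Y$ with laws $\mu_{b,p},\mu_{b,p'},\nu_b$ such that $(X,X')$ and $(X,Y)$ are both optimal couplings. For $g\in\cG_Q$,
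\[|g(X)-g(X')-\nabla g(Y)\cdot(X-X')|\le C|X-X'|\big(|X-X'|+|X-Y|\big).\]
The left side vanishes unless one of $X,X',Y$ lies in $Q$. Let $w_e^Q$ be the integral of the right side over this event, and let
\[v_e^Q(y)=\mathbf 1_Q(y)\,\E[X-X'\mid Y=y].\]
The hypothesis of Lemma \ref{lemm:sampling} then holds with $H=L^2(\nu_b;\R^d)$, $\cG=\cG_Q$, $h_g(p)=\langle g,\mu_{b,p}\rangle$ and $\phi_g=\nabla g$. Note that $\E h_g=\langle g,\nu_b\rangle$.

Write $W_e=\dw(\mu_{b,p},\mu_{b,p'})$. The sets $Q$ have bounded overlap, so
\[\sum_Q\|v_e^Q\|^2\le CW_e^2,\qquad\sum_Qw_e^Q\le CW_e\big(W_e+\dw(\mu_{b,p},\nu_b)\big).\]
By convexity, $\E\,\dw^2(\mu_{b,p},\nu_b)\le\Ej$. Averaging over $b$ and $e$, we get for $0<\lambda\le1$
\begin{equation}\label{eq:kappa}
\E\sum_Q\big(w_e^Q+\|v_e^Q\|^2/\lambda\big)\le CD/\lambda .
\end{equation}

\emph{Step 3: the energy of the pieces.} The function $(\sum_Q|\nabla g_{Q,a}|^2)^{1/2}$ is $C$-Lipschitz, again by bounded overlap. Its norms in $L^2(\nu_b)$ and $L^2(\nu)$ thus differ by at most $C\,\dw(\nu_b,\nu)$. By convexity, $\E\,\dw^2(\nu_b,\nu)\le A_0$. Proposition \ref{prop:pieces} and Lemma \ref{lemm:potential} now give
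\begin{equation}\label{eq:energy}
\E\sum_Q\|\nabla g_{Q,a}\|^2_{L^2(\nu_b)}\le C(A_0+\eps^2).
\end{equation}

\emph{Step 4: summation.} In \eqref{eq:hybrid}, add and subtract $\lambda\|\nabla g_{Q,a}\|_{L^2(\nu_b)}^2$ for each $Q$. Conditionally on $b$, apply Lemma \ref{lemm:sampling} to each $Q$, with $m=C\eps^{-\alpha}$. Since $m\log^6n\le Ck$, we have $j+\sqrt{jm}\log^3n\le C\sqrt{jk}$. By \eqref{eq:kappa} and \eqref{eq:energy}, for all $0<\lambda\le1$,
\[I_{j-1}-I_j\le\frac Cj\Big(\lambda(A_0+\eps^2)+\frac{\sqrt{jk}\,D}{\lambda}\Big).\]
Take $\lambda=\lambda_0(j/k)^{1/4}$ with $0<\lambda_0\le1$, and sum over $j$. Since $\sum_{j\le k}j^{-3/4}\le4k^{1/4}$, inequality \eqref{eq:start} becomes
\[\tfrac14A_0\le C\lambda_0A_0+C\eps^2+CkD/\lambda_0 .\]
Choosing the constant $\lambda_0$ so that $C\lambda_0\le1/8$, we obtain $A\le4A_0\le C(kD+\eps^2)$.
\end{proof}

\section{Appendix: the plane and the line}

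We prove Proposition \ref{prop:noemb} for $N=2$ and $d=1$. This case is due to Austin and Naor (see \cite{ANN}), who showed that $\wass(\R^2)$ has no bi-Lipschitz embedding into $L^1$. As we know no published proof, we include an argument along the lines indicated in \cite{ANN}.

Let $Z=\{1,\dots,M\}^2$ with its grid graph structure, and let $E_M$ be the space of functions $\xi:Z\to\R$ of sum zero. Let $\|\xi\|$ be the least total mass of a flow on the edges with divergence $\xi$. Equivalently, it is the maximum of $\sum\varphi\xi$ over the functions $\varphi$ that are $1$-Lipschitz for the graph distance. We use the following result.

\begin{theo}[Naor--Schechtman \cite{NS}]
Every linear embedding of $E_M$ into an $L^1$ space has distortion at least $c\sqrt{\log M}$.
\end{theo}

\begin{proof}[Proof of Proposition \ref{prop:noemb} for $N=2$]
Quantile functions embed $\wass(\R)$ isometrically into $L^2(0,1)$, so the target lies in a Hilbert space. If the proposition fails, an ultralimit as $\tau\to0$ gives an $(L,0)$-embedding of $\wass([0,1]^2)$ into a Hilbert space.

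For $\|\xi\|\le1/4$ put $\omega_\xi=M^{-2}\sum_z(1+\xi(z))\delta_{z/M}$. We claim that
\[\dw^2(\omega_\xi,\omega_{\xi'})=M^{-4}\|\xi-\xi'\| .\]
Indeed $1+\xi\ge3/4$ everywhere, and an optimal flow for $\xi-\xi'$ has total mass at most $1/2$. It can thus be realized by a plan that moves mass only along single edges, which gives the upper bound. The lower bound holds because $|z-z'|^2$ is at least the graph distance on $Z$.

By homogeneity and another ultralimit, there is a map $\Psi$ from $E_M$ to a Hilbert space with
\[L^{-2}\|\xi-\xi'\|\le|\Psi(\xi)-\Psi(\xi')|^2\le L^2\|\xi-\xi'\| .\]
Average $t^{-1}|\Psi(t\xi+\zeta)-\Psi(t\xi'+\zeta)|^2$ with a right-invariant mean on the solvable group of maps $\xi\mapsto t\xi+\zeta$, $t>0$. The result has the form $\psi(\xi-\xi')$. The function $\psi$ is even, conditionally negative definite, homogeneous of degree one, and within a factor $L^2$ of the norm; in particular it is continuous.

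By Schoenberg's theorem, $e^{-\psi}$ is the characteristic function of a symmetric $1$-stable law. L\'evy's representation of such laws (see \cite[Chapter 2]{ST}) gives $\psi(\xi)=\int|\langle\xi,u\rangle|\,dm(u)$ for some positive measure $m$. So $E_M$ embeds linearly into $L^1(m)$ with distortion at most $L^4$, which is impossible for large $M$.
\end{proof}

\end{document}
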